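\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\sym}[1]{\mathcal S^{#1}}
\newcommand{\psd}[1]{\mathcal S_+^{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\VP}{\mathrm{VP}}
\newcommand{\VNP}{\mathrm{VNP}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cl}{cl}

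\title{\bf The exact power of semidefinite programming:\\ arithmetic circuits, second order cones, and Valiant's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ramana's dual shows that the failure of strong duality in Semidefinite Programming (SDP) can be repaired at polynomial cost. We show that the singularity of the optimality conditions can also be repaired at polynomial cost, and we use this fact to determine what small SDPs can compute exactly.

We prove that: i) a family of polynomials of polynomial degree is the optimal value of polynomial size SDPs if and only if it lies in Valiant's class $\VP$; ii) if a convex set has a small semidefinite lift, then every low degree component of its algebraic boundary has a small arithmetic circuit; iii) near a generic boundary point, every semidefinite lift can be replaced by a second order cone lift which is only polynomially larger. We assume no constraint qualification, strict complementarity, or nondegeneracy.

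As a corollary, Valiant's conjecture $\VP\neq\VNP$ is \emph{equivalent} to a superpolynomial lower bound on the semidefinite lifts of an explicit perturbation of the Euclidean ball. The conjecture also implies such a bound for the hyperbolicity cone of the matching polynomial. The main tool is a weighted analogue of the rank revealing form of an SDP, which we prove to be rigid.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Semidefinite programs and shortcomings of the usual optimality conditions}

Consider the semidefinite program (SDP)
\begin{equation}\label{p}\tag{$P$}
\begin{array}{rl}
\inf & \la C,X\ra\\
\text{s.t.} & \la A_i,X\ra=b_i \quad (i=1,\dots,m)\\
& X\succeq 0.
\end{array}
\end{equation}
Here $C$ and the $A_i$ belong to $\sym n$, the space of symmetric matrices of order $n$, and $\la S,T\ra=\tr(ST)$. The constraint $X\succeq0$ says that $X$ is in the cone $\psd n$ of positive semidefinite (psd) matrices. We call $n+m$ the \emph{size} of \eqref{p}.

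If all data matrices are block diagonal, with common blocks of order at most two, we call \eqref{p} a \emph{second order cone program} (SOCP). The name is justified since $\psd2$ is the three dimensional second order cone.

This paper asks what an SDP of a given size can do \emph{exactly}. The question has two natural forms.
\begin{enumerate}
\item Let all data in \eqref{p} be affine functions of a parameter $u\in\R^k$. We say that the SDP \emph{computes} $\varphi:U\to\R$ on a nonempty open set $U$, if its optimal value is $\varphi(u)$ for all $u\in U$. Which functions do small SDPs compute?
\item A convex set has a \emph{semidefinite lift of size $n$}, if it is an affine image of the feasible set of some \eqref{p} with matrices of order $n$. The lift is a \emph{second order cone lift}, if the constraints and the affine map involve only diagonal blocks of order at most two. Which convex sets have small lifts?
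\end{enumerate}

The optimal value of a linear program is, on a suitable open set, a quotient of two determinants. The natural substitute for an SDP is the system of optimality conditions. Under strict complementarity and nondegeneracy this system has an invertible Jacobian \cite{AHO}, so it gives access to the value function through the implicit function theorem. In general, however, it may have no solution. Even when a solution exists, the obvious equations for it can be extremely singular.

\begin{Example}\label{ex:main}
The system
\[
\Biggl\la \underbrace{\begin{pmatrix}1&0&0\\0&0&0\\0&0&0\end{pmatrix}}_{A_1},X\Biggr\ra=0,\qquad
\Biggl\la \underbrace{\begin{pmatrix}0&0&1\\0&1&0\\1&0&0\end{pmatrix}}_{A_2},X\Biggr\ra=0,\qquad x_{33}=1,\qquad X\succeq0
\]
is taken from \cite[Example 1]{Pataki}. Its only solution is $\diag(0,0,1)$. Suppose we are told that the solution has rank one, and substitute $X=vv^\top$ with $v=(v_1,v_2,1)^\top$. We obtain $v_1^2=0$ and $v_2^2+2v_1=0$, whose root has multiplicity four.

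In order $n$, the constraints $x_{11}=0$, $x_{jj}+2x_{j-1,n}=0$ for $1<j<n$, and $x_{nn}=1$ lead to multiplicity $2^{n-1}$; compare \cite{Sturm}. Such a block can be present in a parametric SDP for every $u$, so choosing $u$ generically does not remove the difficulty.
\end{Example}

\subsection{Main results}

An \emph{arithmetic circuit} builds polynomials from variables and arbitrary real constants using $+$, $-$ and $\times$. We write $L(f)$ for the least number of operations needed to obtain $f$. A \emph{p-family} is a sequence $(f_j)$ of polynomials whose degree and number of variables are polynomially bounded in $j$. It is in $\VP$ if $L(f_j)$ is also polynomially bounded. Throughout, $\poly(\cdot)$ stands for a universal polynomial.

\begin{Theorem}\label{thm:values}
Suppose an SDP of size $s$ computes $\varphi$ on $U\subseteq\R^k$.
\begin{enumerate}
\item\label{values-1} If $p$ is an irreducible polynomial of degree $d$ with $p(u,\varphi(u))=0$ on $U$, then $L(p)\le\poly(s,k,d)$.
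\item\label{values-2} Each point of a dense open subset of $U$ has a neighborhood on which an SOCP of size $\poly(s,k)$ computes $\varphi$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor:vp}
For a p-family $(f_j)$ the following are equivalent:
\begin{enumerate}
\item it is in $\VP$;
\item an SOCP of size $\poly(j)$ computes $f_j$ on the whole space;
\item an SDP of size $\poly(j)$ computes $f_j$ on some nonempty open set.
\end{enumerate}
In this statement the polynomial bounds may depend on the family.
\end{Corollary}

The next theorem is the counterpart of Theorem \ref{thm:values} for lifts.

\begin{Theorem}\label{thm:lifts}
Let $K\subseteq\R^{k+1}$ be a convex semialgebraic set with nonempty interior. Let $\Gamma$ be a nonempty relatively open part of its boundary, and $p$ an irreducible polynomial of degree $d$ that vanishes on $\Gamma$.
\begin{enumerate}
\item\label{lifts-1} If $K$ has a semidefinite lift of size $s$, then $L(p)\le\poly(s,k,d)$.
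\item\label{lifts-2} Suppose that $K$ has a semidefinite lift of size $s$, or that $L(p)\le s$. Then each point of a dense open subset of $\Gamma$ is interior to a polytope $B$ for which $\cl K\cap B$ has a second order cone lift of size $\poly(s,k)$.
\end{enumerate}
\end{Theorem}

Thus, near a generic boundary point, the sizes of the smallest semidefinite lift and the smallest second order cone lift are polynomially related. When $d$ is polynomially bounded, both are polynomially related to $L(p)$. Part \ref{lifts-2} cannot be made global, since $\psd3$ has no second order cone lift at all \cite{Fawzi}.

Valiant's conjecture $\VP\ne\VNP$, over $\R$ or equivalently over $\mathbb C$, says that the permanents are not in $\VP$ \cite{Valiant,Bbook}. It can now be restated as a question on convex bodies. For $d\ge3$ and $0<\epsilon\le2^{-d}$ let
\[
K_{d,\epsilon}=\bigl\{\,u\in\R^{d\times d}:\ \|u\|\le2,\ \ \|u\|^2+\epsilon\per u\le1\,\bigr\},
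\]
where $\|\cdot\|$ is the Frobenius norm. For small $\epsilon$ this is a smooth convex body close to the unit ball.

\begin{Corollary}\label{cor:valiant}
The following are equivalent:
\begin{enumerate}
\item $\VP=\VNP$;
\item for each $d$ and all sufficiently small $\epsilon$, the set $K_{d,\epsilon}$ has a second order cone lift of size $d^{O(1)}$;
\item for each $d$ and some $\epsilon$, the set $K_{d,\epsilon}$ has a semidefinite lift of size $d^{O(1)}$.
\end{enumerate}
\end{Corollary}

We also obtain a lower bound for a well studied cone. The matching polynomial of a graph is
\[
\mu(x,w)=\sum_{M\text{ a matching}}(-1)^{|M|}\prod_{i\text{ not covered by }M}x_i\ \prod_{e\in M}w_e^2 .
\]
Its hyperbolicity cone is the closure of the component of $\{\mu\neq0\}$ that contains $(x,w)=(\mathbf 1,0)$. This cone is a spectrahedron \cite{Amini}, so it does have semidefinite lifts.

\begin{Corollary}\label{cor:matching}
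If $\VP\ne\VNP$, then the hyperbolicity cones of the matching polynomials of complete bipartite graphs have no polynomial size semidefinite lifts.
\end{Corollary}

All these results rest on the following theorem, which assumes no regularity of \eqref{p}.

\begin{Theorem}\label{thm:nonsingular}
Suppose \eqref{p} has a finite optimal value, and let $a^*$ be the vector of its data. Then there is a polynomial system $F(a,z)=0$, with as many equations as $z$ has components, and a real vector $z^*$, such that
\begin{enumerate}
\item $z$ has $\poly(n,m)$ components, and $F$ has a circuit of size $\poly(n,m)$ with rational constants;
\item $F(a^*,z^*)=0$, and $\partial F/\partial z$ is invertible at $(a^*,z^*)$;
\item $z_1^*=\val\eqref{p}$.
\end{enumerate}
\end{Theorem}

Our bounds count variables and operations. We do not bound the bit length of the constants or the radii of the neighborhoods. In particular, we do not settle whether SDP feasibility is in NP in the Turing model. The best upper bound known to us for that problem lies in the counting hierarchy \cite{Meiburg}.

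\subsection{Literature}

Ramana \cite{Ramana} constructed a polynomial size dual that always attains the value of \eqref{p}. Our starting point is Pataki's treatment \cite{Pataki}, which explains this dual through a rank revealing (RR) form of the constraints and connects it to the theory of lifts.

Kolmogorov, Naldi and Zapata \cite{KNZ} construct a polynomial system in which a maximum rank solution of a degenerate SDP is an isolated \emph{real} root. That root can be singular. General deflation \cite{LVZ} removes singularities, but roughly doubles the number of variables in each round. Following a path to a maximum rank solution, as we do, is the idea of \cite{SWW}. Puiseux expansions of the central path are studied in \cite{BM}.

For lifts we refer to the survey \cite{FGPST}. The known general lower bounds in terms of the algebraic boundary use its degree $d$, and have order $\sqrt{\log d}$ \cite{GPT,FS}. Unconditional superpolynomial bounds are known for several polytopes \cite{LRS}. Some convex semialgebraic sets \cite{S18}, and even some hyperbolicity cones \cite{OpenAI}, have no semidefinite lift.

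For descriptions \emph{without} projection, exponential bounds for certain nonexplicit hyperbolicity cones appear in \cite{RRSW}. The closest predecessor of our lower bounds is due to Oliveira \cite{Oliveira}, who proved Corollary \ref{cor:matching} for such descriptions. There the boundary polynomial divides a small determinant, so Kaltofen's factor theorem \cite{Kaltofen} applies. After a projection no such determinant is available, and multiplicities can be exponential. For factors of exponential multiplicity, B\"urgisser's theorem \cite{Bfactors} bounds only the approximate (border) complexity.

In the other direction, Helton and Nie \cite{HN} and Scheiderer \cite{S21,S25} proved that sufficiently smooth and curved sets have semidefinite, and even second order cone, lifts. Our Lemma \ref{lem:curved} follows Scheiderer's idea of writing the slack as a weighted sum of squared differences; the new point is the polynomial size. Simulating a circuit by convex constraints, as in the easy implication of Corollary \ref{cor:vp}, is due to Tarasov and Vyalyi \cite{TV}.

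\subsection{Contributions}

We pass between SDPs, SOCPs and circuits through one intermediate object: a square polynomial system with an invertible Jacobian. The main step is to get from an arbitrary SDP to such a system. It has two parts.
\begin{enumerate}
\item We attach a \emph{weight} to each coordinate, and thus to each position of a symmetric matrix. The resulting staircase structure of the constraints plays the role of the RR form. The weights may have exponentially large denominators, but the equations use only the order in which they put the positions.
\item We prove that this structure is \emph{rigid}: no nonzero first order motion of the underlying flag of subspaces preserves it. Hence all singularities are removed in a single step, whatever the singularity degree of the SDP.
\end{enumerate}

\subsection{Organization of the paper and guide to the reader}

Subsection \ref{sub:prelim} collects the facts we use. In Section \ref{sec:nonsingular} we prove Theorem \ref{thm:nonsingular}:
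\begin{itemize}
\item Subsection \ref{sub:weights} constructs the weights;
\item Subsection \ref{sub:rigid} proves rigidity;
\item Subsection \ref{sub:equations} writes down the equations;
\item Subsection \ref{sub:intuition} explains why the construction works.
\end{itemize}
In Section \ref{sec:consequences} we turn nonsingular systems into circuits and into second order cone lifts, and prove the remaining results. A reader who accepts Theorem \ref{thm:nonsingular} can go from Subsection \ref{sub:prelim} directly to Section \ref{sec:consequences}.

\subsection{Preliminaries}\label{sub:prelim}

We use two standard facts on semialgebraic functions \cite{BCR}. Such a function on an open set is analytic on a dense open subset. Such a function of one variable $t$ has a convergent Puiseux expansion for small $t>0$. In particular, if $g(t)$ is semialgebraic and bounded, then $g(t)$ converges and $tg'(t)\to0$ as $t\searrow0$.

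We need only the following properties of Ramana's dual.

\begin{Proposition}[{\cite{Ramana}; see \cite[Theorem 1]{Pataki}}]\label{prop:ramana}
There is a maximization problem of size $\poly(n,m)$, with a linear objective, linear equations, and free and psd variables, with the following properties. Its data are affine functions, with rational coefficients, of the data of \eqref{p}. Whenever $\val\eqref{p}$ is finite, its optimal value equals $\val\eqref{p}$ and is attained. \qed
\end{Proposition}

Any such problem can be written in the form \eqref{p}: we negate the objective, split the free variables into differences of nonnegative ones, and collect all blocks in one matrix. We do this without further mention.

The intermediate object of the paper is the following.

\begin{Definition}
Let $\varphi$ be analytic near $u_0\in\R^k$. A \emph{presentation of size $N$} of $\varphi$ at $u_0$ consists of a polynomial map $q:\R^k\times\R^N\to\R^N$ of degree at most two and an analytic map $z(u)$, such that near $u_0$
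\[
q(u,z(u))=0,\qquad \frac{\partial q}{\partial z}(u,z(u))\text{ is invertible},\qquad z_1(u)=\varphi(u).
\]
\end{Definition}

The restriction on the degree is harmless. Suppose a square system $F(u,z)=0$ with $N$ unknowns has a circuit with $s$ operations. Introduce one unknown and one equation for each operation. The new equations have a unit triangular Jacobian in the new unknowns, and the Schur complement of this block is $\partial F/\partial z$. So a nonsingular solution branch of $F$ gives a presentation of size $N+s$.

\begin{Proposition}\label{prop:circuit-to-pres}
Let $\varphi$ be semialgebraic, and suppose $p(u,\varphi(u))=0$ on an open set $U$, where $p(u,y)$ is irreducible. Then $\varphi$ has a presentation of size at most $L(p)+1$ at each point of a dense open subset of $U$.
\end{Proposition}
\begin{proof}
The polynomial $p$ must involve $y$, so $p$ and $\partial p/\partial y$ are coprime in $\R(u)[y]$. Hence $\partial p/\partial y$ is nonzero at $(u,\varphi(u))$ for $u$ outside a proper algebraic set. Apply the preceding remark to the single equation $p(u,y)=0$.
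\end{proof}

\section{A nonsingular system for every SDP}\label{sec:nonsingular}

Until the proof of Theorem \ref{thm:nonsingular} we study a feasible system of the form
\begin{equation}\label{eq:hom}
\la A_i,X\ra=0\quad(i=1,\dots,m),\qquad x_{nn}=1,\qquad X\succeq0.
\end{equation}
The constraints of \eqref{p} take this form if we replace $A_i$ by $\diag(A_i,-b_i)$. The original variable is then the upper left block of the new one.

Three subspaces of $\sym n$ play the main role:
\[
\M^0=\operatorname{span}\{A_1,\dots,A_m\},\qquad
\M^-=\{Z\in\M^0:\tr Z=0\},\qquad
\M^+=\M^0+\R I .
\]
In the chain $\M^-\subseteq\M^0\subseteq\M^+$ the dimension grows by at most one at each step.

\subsection{Weights and a weighted rank revealing form}\label{sub:weights}

\begin{Definition}
Fix numbers $h_1\le\dots\le h_n$.
\begin{enumerate}
\item The \emph{weight} of position $(i,j)$ is $h_i+h_j$. We let $\F_\lambda\subseteq\sym n$ consist of the matrices that vanish in all positions of weight larger than $\lambda$.
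\item The \emph{weight} of a nonzero $Z\in\sym n$ is the least $\lambda$ with $Z\in\F_\lambda$. Its \emph{leading part} $\lead Z$ is obtained by keeping the entries of that weight and setting the others to zero.
\item For a subspace $\N$, we let $\lead\N$ be the span of the leading parts of its nonzero elements.
\item An $n\times n$ matrix $W$ is \emph{raising} if $w_{ij}=0$ unless $h_i<h_j$.
\end{enumerate}
\end{Definition}

Write $H=\diag(h_1,\dots,h_n)$ and $t^H=\diag(t^{h_1},\dots,t^{h_n})$. If $Z$ has weight $\lambda$, then $t^\lambda\, t^{-H}Zt^{-H}\to\lead Z$ as $t\searrow0$. Choose a basis of $\N$ compatible with the chain of subspaces $\N\cap\F_\lambda$. Its leading parts form a basis of $\lead\N$. Therefore
\begin{equation}\label{eq:limit-subspace}
\dim\lead\N=\dim\N,\qquad t^{-H}\N t^{-H}\to\lead\N\quad\text{as }t\searrow0,
\end{equation}
where convergence means convergence of the orthogonal projections.

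\begin{Lemma}\label{lem:weights}
There are numbers $h_1\le\dots\le h_n$, a permutation matrix $\Pi$, and a raising matrix $W^*$ with the following properties. Let $V=\Pi(I+W^*)$, and let $\N^\sigma=V^\top\M^\sigma V$ for $\sigma\in\{-,0,+\}$.
\begin{enumerate}
\item\label{weights-1} The columns $v_j$ of $V$ with $h_j=1/2$ span the range of a maximum rank solution of \eqref{eq:hom}.
\item\label{weights-2} There is a positive definite $\bar Y$ such that $\bar Y\in\lead\N^+$ and $\bar Y^{-1}\perp\lead\N^-$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Step 1: a path.} For $t>0$ consider
\begin{equation}\label{eq:path}
X\in tI+(\M^0)^\perp,\qquad Y\in tI+\M^0,\qquad XY=tI,\qquad X,Y\succ0 .
\end{equation}
These are the central path equations of a primal--dual pair in which $tI$ is strictly feasible on both sides. So they have a unique solution $(X_t,Y_t)$ \cite[Theorem 3.1]{deKlerk}, and this solution is semialgebraic in $t$.

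Expanding $\la X_t-tI,Y_t-tI\ra=0$ gives $\tr X_t+\tr Y_t=n(1+t)$. Thus, as $t\searrow0$, the matrix $X_t$ converges to a psd matrix $X_0\in(\M^0)^\perp$. Also, for $t\le1$,
\begin{equation}\label{eq:Ybounds}
\frac{t}{2n}I\preceq Y_t\preceq 2nI .
\end{equation}

We next claim that for small $t$
\begin{equation}\label{eq:speed}
tY_t'\preceq\sqrt n\,Y_t .
\end{equation}
Drop the subscript $t$. Differentiating $X/t$ and $Y/t$ shows that $tX'-X\in(\M^0)^\perp$ and $tY'-Y\in\M^0$. Put
\[
E_1=X^{-1/2}(tX'-X)X^{-1/2},\qquad E_2=Y^{-1/2}(tY'-Y)Y^{-1/2}.
\]
Since $Y=tX^{-1}$, we have $\la E_1,E_2\ra=0$. Differentiating $XY=tI$ gives $E_1+E_2=-I$. Hence $\|E_1\|\le\sqrt n$. Now \eqref{eq:speed} follows from $Y^{-1/2}(tY')Y^{-1/2}=E_2+I=-E_1$.

\emph{Step 2: the weights and the basis.} For a fixed vector $v\ne0$ we have $v^\top Y_tv\sim c\,t^{2h(v)}$, where $c>0$ and $h(v)$ is rational. By \eqref{eq:Ybounds}, $0\le h(v)\le1/2$. The sets
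\[
\mathcal V_h=\{v\in\R^n: v^\top Y_tv=O(t^{2h})\}
\]
form a decreasing chain of subspaces. So there are rationals $h_1\le\dots\le h_n$ in $[0,1/2]$ and an invertible matrix $V$, with columns $v_j$, such that
\begin{equation}\label{eq:adapted}
\mathcal V_h=\operatorname{span}\{v_j:h_j\ge h\}\quad\text{for all }h .
\end{equation}

Partition the indices into blocks with equal $h_j$. Multiplying $V$ on the right by an invertible block lower triangular matrix preserves \eqref{eq:adapted}. Gaussian elimination with row pivoting, starting at the last column, writes $V$ as a product of a permutation matrix, a unit upper triangular matrix, and a lower triangular matrix. Thus we can arrange $V=\Pi(I+W^*)$ with $W^*$ raising.

\emph{Step 3: proof of part \ref{weights-1}.} If $Z\in(\M^0)^\perp$ is psd, then $\la Z,Y_t\ra=t\tr Z$. So the range of $Z$ is contained in $\mathcal V_{1/2}$.

Conversely, let $v\in\mathcal V_{1/2}$. Then $v^\top X_t^{-1}v\le c$ for some $c>0$ and all small $t$. Hence $X_t\succeq vv^\top/c$, and in the limit $X_0\succeq vv^\top/c$.

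Thus the range of $X_0$ equals $\mathcal V_{1/2}$, and it contains the range of every solution of \eqref{eq:hom}. Since \eqref{eq:hom} is feasible, the last diagonal entry of $X_0$ is positive. A multiple of $X_0$ is then a maximum rank solution.

\emph{Step 4: proof of part \ref{weights-2}.} Let $Z_t=t^{-H}V^\top Y_tVt^{-H}$. This matrix is psd, semialgebraic in $t$, and has a bounded diagonal. So it converges to some $\bar Y\succeq0$, and $tZ_t'\to0$. We have
\[
t^{-H}V^\top(tY_t')Vt^{-H}=tZ_t'+HZ_t+Z_tH .
\]
Taking limits in \eqref{eq:speed}, we see that $S:=\sqrt n\,\bar Y-H\bar Y-\bar YH$ is psd.

Suppose $\bar Yx=0$. Then $x^\top Sx=0$, so $Sx=0$, which means $\bar YHx=0$. Thus the nullspace of $\bar Y$ is invariant under $H$. If it were nonzero, it would contain an $x\ne0$ with $Hx=hx$ for some $h$. For $v=Vx$ we would get
\[
v^\top Y_tv=t^{2h}\,x^\top Z_tx=o(t^{2h}),
\]
so $h(v)>h$. This contradicts \eqref{eq:adapted}, because $v$ is a nonzero combination of columns with $h_j=h$. Hence $\bar Y\succ0$.

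Finally, \eqref{eq:path} gives $Y_t\in\M^+$ and $Y_t^{-1}=X_t/t\perp\M^-$. Therefore $Z_t\in t^{-H}\N^+t^{-H}$ and $Z_t^{-1}\perp t^{-H}\N^-t^{-H}$. We let $t\searrow0$ and use \eqref{eq:limit-subspace}.
\end{proof}

\begin{Example}\label{ex:weights}(Example \ref{ex:main} continued)
Solving \eqref{eq:path} shows that the diagonal of $Y_t$ is asymptotic to $(3/2,\ \sqrt{t/2},\ t)$. We can take $V=I$ and $h=(0,\tfrac14,\tfrac12)$. The weights of the positions and the matrix $\bar Y$ are
\[
\begin{pmatrix}0&1/4&1/2\\1/4&1/2&3/4\\1/2&3/4&1\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}3/2&0&1/\sqrt2\\0&1/\sqrt2&0\\1/\sqrt2&0&1\end{pmatrix}
=\tfrac32A_1+\tfrac1{\sqrt2}A_2+\lead I .
\]
\end{Example}

\subsection{The weighted form is rigid}\label{sub:rigid}

Suppose we move $V$ to $V(I+\tau\Omega)$. To first order in $\tau$, a matrix $Z=V^\top AV$ then moves in the direction
\[
\rho_\Omega(Z):=\Omega^\top Z+Z\Omega .
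\]
The next lemma shows that a nonzero raising $\Omega$ disturbs one of the intersections $\N^\sigma\cap\F_\lambda$ already to first order.

\begin{Lemma}\label{lem:rigid}
In the setting of Lemma \ref{lem:weights}, suppose $\Omega$ is raising and
\begin{equation}\label{eq:tangent}
\rho_\Omega(\N^\sigma\cap\F_\lambda)\subseteq\N^\sigma+\F_\lambda
\end{equation}
for all $\sigma\in\{-,0,+\}$ and all weights $\lambda$. Then $\Omega=0$.
\end{Lemma}

\begin{proof}
Assume $\Omega\neq0$. Let $\delta>0$ be the largest value of $h_j-h_i$ over the nonzero entries $\omega_{ij}$. Let $\Theta\ne0$ be obtained from $\Omega$ by keeping only the entries with $h_j-h_i=\delta$. The operator $\rho_\Theta$ sends matrices supported in weight $\lambda$ to matrices supported in weight $\lambda+\delta$. In particular, it is nilpotent.

We claim that $\rho_\Theta$ maps each $\lead\N^\sigma$ into itself. Let $Z\in\N^\sigma$ have weight $\lambda$. Then $\rho_\Omega(Z)\in\F_{\lambda+\delta}$, and its part of weight $\lambda+\delta$ is $\rho_\Theta(\lead Z)$. By \eqref{eq:tangent}, some $Z'\in\N^\sigma$ agrees with $\rho_\Omega(Z)$ in all positions of weight larger than $\lambda$. So $\rho_\Theta(\lead Z)$ is either zero or equal to $\lead Z'$. This proves the claim.

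By \eqref{eq:limit-subspace}, the quotients $\lead\N^+/\lead\N^0$ and $\lead\N^0/\lead\N^-$ have dimension at most one. A nilpotent operator on such a space is zero. Hence $\rho_\Theta(\bar Y)\in\lead\N^0$ and $\rho_\Theta^2(\bar Y)\in\lead\N^-$. Since $\bar Y^{-1}\perp\lead\N^-$, we obtain
\[
0=\bigl\la\bar Y^{-1},\ (\Theta^\top)^2\bar Y+2\Theta^\top\bar Y\Theta+\bar Y\Theta^2\bigr\ra
=2\tr(\Theta^2)+2\,\|\bar Y^{1/2}\Theta\bar Y^{-1/2}\|^2 .
\]
As $\Theta$ is strictly upper triangular, $\tr(\Theta^2)=0$. Thus $\Theta=0$, a contradiction.
\end{proof}

\subsection{The equations, and the proof of Theorem \ref{thm:nonsingular}}\label{sub:equations}

\begin{Lemma}\label{lem:feasible}
Some solution of \eqref{eq:hom} is part of a nonsingular real root of a square polynomial system with $\poly(n,m)$ unknowns. This system has a circuit of size $\poly(n,m)$ with rational constants, whose inputs are the unknowns and the entries of the $A_i$.
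\end{Lemma}

\begin{proof}
We first find equations for the basis. The unknowns $w$ are the free entries of a raising matrix $W$. Put $V(w)=\Pi(I+W)$, and let $w^*$ correspond to $W^*$.

Each $\M^\sigma$ is spanned by at most $m+1$ matrices $B_i$ whose entries are polynomials of degree at most two in the data. For $\M^0$ and $\M^+$ this is clear. For $\M^-$ take the $A_i$ if all their traces vanish. Otherwise fix $j$ with $\tr A_j\ne0$, and take $(\tr A_j)A_i-(\tr A_i)A_j$.

Fix $\sigma$ and a weight $\lambda$. Let $T(w)$ be the matrix whose $i$th column lists the entries of $V(w)^\top B_iV(w)$ of weight larger than $\lambda$. Let $r$ be the rank of $T(w^*)$. After permuting rows and columns, write
\[
T=\begin{pmatrix}T_{11}&T_{12}\\T_{21}&T_{22}\end{pmatrix},
\]
where $T_{11}$ has order $r$ and is invertible at $w^*$. Consider the minors of order $r+1$ that contain $T_{11}$. They are the entries of $\det(T_{11})\,(T_{22}-T_{21}T_{11}^{-1}T_{12})$, and they vanish at $w^*$.

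Let $\dot T$ be the derivative of $T$ at $w^*$ in a direction $\dot W$. The derivatives of our minors are the entries of
\[
\det(T_{11})\begin{pmatrix}-T_{21}T_{11}^{-1}&I\end{pmatrix}\dot T\begin{pmatrix}-T_{11}^{-1}T_{12}\\ I\end{pmatrix}.
\]
They all vanish exactly when $\dot T$ maps the nullspace of $T(w^*)$ into its range. The derivative of $V(w)$ is $V\Omega$, where $\Omega=(I+W^*)^{-1}\dot W$ is raising. So the last condition is precisely \eqref{eq:tangent} for this $\sigma$ and $\lambda$.

Now collect these minors for all $\sigma$ and $\lambda$. By Lemma \ref{lem:rigid}, no nonzero $\dot W$ annihilates all their gradients. Hence we can select as many of them as $w$ has components, so that the Jacobian at $w^*$ is invertible. Each is a determinant of order at most $m+1$, so it has a circuit of size $\poly(n,m)$ \cite{Berkowitz}.

It remains to find equations for $X$. Let $V_2(w)$ consist of the columns of $V(w)$ with $h_j=1/2$, and substitute $X=V_2(w)SV_2(w)^\top$ into the equations of \eqref{eq:hom}. At $w=w^*$ we get a linear system in the symmetric matrix $S$. By part \ref{weights-1} of Lemma \ref{lem:weights}, it has a positive definite solution.

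Keep a maximal set of these equations that is independent at $w^*$. Fix the remaining free entries of $S$ at rational values for which the solution is still positive definite. We obtain a square system in $S$, which is nonsingular at $w^*$.

Finally, take the selected minors, this linear system, and the equations $X=V_2(w)SV_2(w)^\top$. Their Jacobian in $(w,S,X)$ is block triangular with invertible diagonal blocks, and the resulting $X$ solves \eqref{eq:hom}.
\end{proof}

\begin{Example}(Example \ref{ex:main} continued)
Here $V(w)$ is unit upper triangular with entries $w_{12},w_{13},w_{23}$. The entries of positive weight are
\[
\begin{array}{c|ccccc}
\text{position}&(1,2)&(2,2)&(1,3)&(2,3)&(3,3)\\ \hline
V(w)^\top A_1V(w)&w_{12}&w_{12}^2&w_{13}&w_{12}w_{13}&w_{13}^2\\
V(w)^\top A_2V(w)&0&1&1&w_{12}+w_{23}&w_{23}^2+2w_{13}
\end{array}
\]
For $\lambda=0$ we require this array to have rank one. For $\lambda=1/2$ we require its last two columns to vanish. Among the resulting equations are
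\[
w_{12}=0,\qquad w_{13}-w_{12}^2=0,\qquad w_{12}+w_{23}=0 .
\]
Their root $w^*=0$ is nonsingular. The last column of $V(w)$ is the vector $v$ of Example \ref{ex:main}, which was a fourfold root there.
\end{Example}

\begin{proof}[Proof of Theorem \ref{thm:nonsingular}]
Write Ramana's dual of \eqref{p} as a minimization problem $(P_1)$. By Proposition \ref{prop:ramana}, its optimal value is $-\val\eqref{p}$, and is attained. Let $(P_2)$ be Ramana's dual of $(P_1)$. It attains the same value as $(P_1)$.

Consider the system consisting of the constraints of $(P_1)$ and $(P_2)$, and the equation that makes their objectives equal. It is feasible, has size $\poly(n,m)$, and its data are rational affine functions of $a^*$. At each of its solutions the common objective value is $-\val\eqref{p}$.

Bring this system into the form \eqref{eq:hom} and apply Lemma \ref{lem:feasible}. Add an unknown $z_1$, with the equation that $z_1$ is the negative of the objective of $(P_1)$. The Jacobian stays invertible.
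\end{proof}

\subsection{Remarks for better intuition}\label{sub:intuition}

\begin{enumerate}
\item The range of a maximum rank solution is determined by inequalities, through deductions of the form ``$v^2\le0$, hence $v=0$.'' Each such deduction can double the multiplicity of the equations. We avoid this by solving for the entire flag $\mathcal V_h$, although only its smallest member is needed.
\item The flag need not be determined by $\M^0$ alone. For instance, a symmetry of the constraints may move it. The subspaces $\M^-$ and $\M^+$ record the matrix $I$ from which the path \eqref{eq:path} was built, and so break such symmetries.
\item In Lemma \ref{lem:rigid} positivity is used only in the last line, where a second derivative turns out to be a squared norm. A similar mechanism underlies the smoothness of the instability strata in geometric invariant theory \cite{Kirwan}, and suggested our argument.
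\end{enumerate}

\section{Circuits and lifts}\label{sec:consequences}

\subsection{From SDPs to presentations}

\begin{Lemma}\label{lem:sdp-to-pres}
Suppose an SDP of size $s$ computes $\varphi$ on $U\subseteq\R^k$. Then $\varphi$ has a presentation of size $\poly(s,k)$ at each point of a dense open subset of $U$.
\end{Lemma}

\begin{proof}
The set of points with a presentation of a given size is open. The optimal value is a semialgebraic function of $u$. So it suffices to find one such point in each open ball $U'\subseteq U$ on which $\varphi$ is analytic.

Let $a(u)$ be the data of the SDP. Since the constants in Theorem \ref{thm:nonsingular} are rational, only countably many systems $F$ arise as $u$ ranges over $U'$. For each $F$, consider the nonsingular solutions $(u,z)$ of $F(a(u),z)=0$. By the implicit function theorem, they form a countable union of graphs of analytic maps $z(u)$ defined on open balls.

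By Theorem \ref{thm:nonsingular}, at every $u\in U'$ one of these countably many maps satisfies $z_1(u)=\varphi(u)$. So one of them, defined on a ball $U''$, does so on a subset of $U'\cap U''$ of positive measure. The set $U'\cap U''$ is connected, and both functions are analytic on it. Hence they agree on all of it. The remark in Subsection \ref{sub:prelim} turns $F(a(u),z)=0$ into a presentation.
\end{proof}

\subsection{From presentations to circuits}

The proof of the next lemma follows Kaltofen's method of recovering a polynomial from a power series root \cite{Kaltofen}.

\begin{Lemma}\label{lem:pres-to-circuit}
Suppose $\varphi$ has a presentation of size $N$ at $u_0\in\R^k$. If $p$ is irreducible of degree $d$, and $p(u,\varphi(u))=0$ near $u_0$, then $L(p)\le\poly(N,k,d)$.
\end{Lemma}

\begin{proof}
After moving $u_0$ slightly, we may assume that $p(u_0,y)$ is not the zero polynomial. We work with power series in $t$ whose coefficients are polynomials in $u$.

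Let $J$ be the constant matrix $\partial q/\partial z$ at $(u_0,z(u_0))$. Put
\[
z^{(0)}=z(u_0),\qquad z^{(j+1)}=z^{(j)}-J^{-1}q(u_0+tu,z^{(j)}).
\]
If $e=z^{(j)}-z(u_0+tu)$ is divisible by $t$, then $q(u_0+tu,z^{(j)})=(J+O(t))e$. So by induction $z^{(j)}\equiv z(u_0+tu)$ modulo $t^{j+1}$. We perform $d^2$ steps, with all arithmetic modulo $t^{d^2+1}$. This computes the coefficients of $\psi(t):=\varphi(u_0+tu)$ up to order $d^2$ with $\poly(N,k,d)$ operations.

Let $P(t,y)=p(u_0+tu,y)$. It involves $y$ and has total degree $d$ in $(t,y)$. The substitution $u\mapsto u_0+tu$ is an automorphism of $\R[t,t^{-1},u,y]$, and $t$ does not divide $P$. So $P$ is irreducible in $\R[t,u,y]$, and by Gauss's lemma also in $\R(u)[t,y]$.

Now consider all $G\in\R(u)[t,y]$ of total degree at most $d$ with
\begin{equation}\label{eq:annihilate}
G(t,\psi(t))\equiv0\pmod{t^{d^2+1}}.
\end{equation}
We claim that they are exactly the multiples of $P$ by elements of $\R(u)$. Clearly $P$ is a solution. A nonzero solution $G$ must involve $y$. The resultant of $P$ and $G$ with respect to $y$ is a polynomial in $t$ of degree at most $d^2$, and lies in the ideal $(P,G)$. Substituting $y=\psi(t)$ shows that it is divisible by $t^{d^2+1}$, so it is zero. Thus $P$ divides $G$, and the claim follows by comparing degrees.

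Choose a power $y^b$ that occurs in $p(u_0,y)$, and require $G$ and $P$ to have the same coefficient of $t^0y^b$. This coefficient is a real constant. Together with \eqref{eq:annihilate} we get a linear system over $\R(u)$ with $O(d^2)$ equations and unknowns, whose only solution is $P$. We solve it by Gaussian elimination, set $t=1$, and replace $u$ by $u-u_0$.

This computes $p$ with $\poly(N,k,d)$ operations, including divisions. By Strassen's theorem \cite{Strassen}, divisions can be removed from the computation of a polynomial at a cost polynomial in the number of operations, the number of variables, and the degree.
\end{proof}

\subsection{From presentations to second order cone lifts}

For a closed box $B$ in the domain of $\varphi$, let
\[
E_B=\{(u,y):u\in B,\ y\ge\varphi(u)\}.
\]

\begin{Lemma}\label{lem:curved}
Suppose $\varphi$ has a presentation of size $N$ at $u_0\in\R^k$, and $\nabla^2\varphi(u_0)\succ0$. Then for every sufficiently small box $B$ centered at $u_0$, the set $E_B$ has a second order cone lift of size $O((N+k)^2)$.
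\end{Lemma}

\begin{proof}
After translating, assume $u_0=0$ and $z(0)=0$. Let $\nu=N+k$ and $\zeta(u)=(u,z(u))\in\R^\nu$. Write $q(\zeta)=J\zeta+Q(\zeta,\zeta)$, with $J$ linear and $Q$ symmetric bilinear. We first decompose the slack
\[
D(u,v)=\varphi(u)-\varphi(v)-\nabla\varphi(v)^\top(u-v).
\]

Put $\Delta=\zeta(u)-\zeta(v)$. Since $q$ vanishes at both points,
\begin{align}
q'(\zeta(v))\Delta+Q(\Delta,\Delta)&=0,\label{eq:taylor}\\
J\Delta+Q(\zeta(u),\Delta)+Q(\zeta(v),\Delta)&=0.\label{eq:secant}
\end{align}
Let $\ell(v)^\top$ be the first row of $(\partial q/\partial z)^{-1}$ at $\zeta(v)$. Implicit differentiation gives $\nabla\varphi(v)^\top=-\ell(v)^\top\partial q/\partial u$. Hence, by \eqref{eq:taylor},
\begin{equation}\label{eq:D}
D(u,v)=\ell(v)^\top q'(\zeta(v))\Delta=-\ell(v)^\top Q(\Delta,\Delta).
\end{equation}

The nullspace of $J$ consists of the vectors $x=\zeta'(0)\delta$ with $\delta\in\R^k$. Take $v=0$ and $u=\tau\delta$ in \eqref{eq:D}, and compare the terms of order $\tau^2$. We get
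\[
-\ell(0)^\top Q(x,x)=\tfrac12\delta^\top\nabla^2\varphi(0)\delta .
\]
So this form is positive definite on the nullspace of $J$. Therefore, for a sufficiently large $\gamma$, the form
\[
G(x)=-\ell(0)^\top Q(x,x)+\gamma\|Jx\|^2
\]
is positive definite on $\R^\nu$. Define two further quadratic forms in $x$:
\begin{align*}
G^1_u(x)&=\tfrac12G(x)+\gamma\,(Jx)^\top Q(\zeta(u),x),\\
G^2_v(x)&=\tfrac12G(x)+\gamma\,(Jx)^\top Q(\zeta(v),x)-(\ell(v)-\ell(0))^\top Q(x,x).
\end{align*}
Adding $\gamma(J\Delta)^\top$ times \eqref{eq:secant} to \eqref{eq:D} gives $D(u,v)=G^1_u(\Delta)+G^2_v(\Delta)$.

Choose linear coordinates $x_1,\dots,x_\nu$ in which $G/2$ has the identity matrix. If $B$ is small, the matrices of $G^1_u$ and $G^2_v$ are diagonally dominant for all $u,v\in B$. So both forms are nonnegative combinations of the $\nu^2$ squares $x_i^2$ and $(x_i\pm x_j)^2$, $i<j$. Composing these linear forms with $\zeta$ gives functions $g_1,\dots,g_{\nu^2}$ on $B$ such that
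\[
D(u,v)=\sum_{i=1}^{\nu^2}\bigl(\alpha_i(u)+\beta_i(v)\bigr)\bigl(g_i(u)-g_i(v)\bigr)^2,\qquad\alpha_i,\beta_i\ge0 .
\]
Now use the identity
\[
(g(u)-g(v))^2=\left\la\begin{pmatrix}1&g(u)\\g(u)&g(u)^2\end{pmatrix},\begin{pmatrix}g(v)^2&-g(v)\\-g(v)&1\end{pmatrix}\right\ra .
\]
It yields maps $S_i,R_i:B\to\psd2$ with $D(u,v)=\sum_{i=1}^{2\nu^2}\la S_i(u),R_i(v)\ra$.

We turn this factorization into a lift as in \cite{GPT}. Consider the variables $u\in B$, $y\in\R$, $\eta\ge0$ and $Z_i\in\psd2$, subject to
\begin{equation}\label{eq:lift}
y-\varphi(v)-\nabla\varphi(v)^\top(u-v)=\eta+\sum_i\la Z_i,R_i(v)\ra\qquad\text{for all }v\in B .
\end{equation}
These equations are affine in the variables, so $O(\nu^2)$ of them imply the rest.

If $(u,y)\in E_B$, then \eqref{eq:lift} holds with $\eta=y-\varphi(u)$ and $Z_i=S_i(u)$. Conversely, taking $v=u$ in \eqref{eq:lift} gives $y\ge\varphi(u)$. So the projection onto $(u,y)$ is $E_B$.
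\end{proof}

The boundary of a convex set may be ruled everywhere; for example, this is true of every cone. So we also need to allow flat directions.

\begin{Lemma}\label{lem:flat}
Suppose $\varphi$ has a presentation of size $N$ at $u_0\in\R^k$. Suppose also that near $u_0$ it is convex and its Hessian has constant rank. Then for every sufficiently small box $B$ centered at $u_0$, the set $E_B$ has a second order cone lift of size $O(k(N+k)^2)$.
\end{Lemma}

\begin{proof}
Let $r$ be the rank of the Hessian. If $r=0$, then $\varphi$ is affine. If $r=k$, we use Lemma \ref{lem:curved}. Otherwise, permute the coordinates so that $u=(x,w)$, where $x\in\R^r$ and $\varphi_{xx}(u_0)\succ0$. Write $u_0=(x_0,w_0)$.

The map $(x,w)\mapsto(\varphi_x,w)$ is invertible near $u_0$. Let $(x(\xi,w),w)$ be its inverse, on a product of small balls around $\xi_0=\varphi_x(u_0)$ and $w_0$. Define
\[
\psi(\xi,w)=\varphi(x(\xi,w),w)-\xi^\top x(\xi,w).
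\]
Then $\psi_\xi=-x(\xi,w)$ and $\psi_{ww}=\varphi_{ww}-\varphi_{wx}\varphi_{xx}^{-1}\varphi_{xw}$. The last matrix is zero, since the Hessian has rank $r$. So $\psi$ is affine in $w$ for each $\xi$, and hence so is the point of the graph
\[
c(\xi,w)=\bigl(x(\xi,w),\ w,\ \varphi(x(\xi,w),w)\bigr).
\]

Choose a small simplex, with vertices $w^1,\dots,w^{k-r+1}$, that contains $w_0$ in its interior. Each function $\varphi(\cdot,w^j)$ satisfies the assumptions of Lemma \ref{lem:curved} at $x(\xi_0,w^j)$. So there are boxes $B_j$ centered at these points, and an upper bound $\bar y$ for $\varphi$ near $u_0$, such that the compact sets
\[
C_j=\{(x,w^j,y):x\in B_j,\ \varphi(x,w^j)\le y\le\bar y\}
\]
have second order cone lifts of size $O((N+k)^2)$.

Their convex hull has a lift of size $O(k(N+k)^2)$, by the following standard construction \cite{BN}. Multiply all constant terms of the $j$th lift by a new variable $\theta_j\ge0$, require $\sum_j\theta_j=1$, and add the projected points. When $\theta_j=0$, the $j$th point is a recession direction of the bounded set $C_j$, so it is zero.

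Let $C'$ be this convex hull plus the upward vertical ray. By convexity, $C'$ lies in the epigraph of $\varphi$. On the other hand, each point of the graph over a small box $B$ has the form $c(\xi,w)$, with $\xi$ near $\xi_0$ and $w$ in the simplex. It is therefore a convex combination of the points $c(\xi,w^j)\in C_j$. Hence $E_B=C'\cap(B\times\R)$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:values} and \ref{thm:lifts}}

\begin{proof}[Proof of Theorem \ref{thm:values}]
Part \ref{values-1} follows from Lemmas \ref{lem:sdp-to-pres} and \ref{lem:pres-to-circuit}.

For part \ref{values-2}, let $u_0$ be a point given by Lemma \ref{lem:sdp-to-pres}. For large $\gamma$, the function $\varphi(u)+\gamma\|u\|^2$ has a positive definite Hessian at $u_0$, and a presentation with one more unknown. Let $E_B$ be its epigraph over a box given by Lemma \ref{lem:curved}. For $u\in B$,
\[
\varphi(u)=\min\{\,y-\gamma\,u^\top u'\ :\ (u',y)\in E_B,\ u'=u\,\}.
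\]
With the lift of $E_B$, this is an SOCP of size $\poly(s,k)$ whose data are affine in $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifts}]
Take any point of $\Gamma$. Choose affine coordinates $(u,y)$ with this point as the origin, and with an interior point of $K$ on the positive $y$ axis. This changes $L(p)$ by at most $O(k^2)$. Near the origin, $\cl K$ is the epigraph of the finite, convex, semialgebraic function
\[
\varphi(u)=\inf\{y:(u,y)\in K\},
\]
and $p(u,\varphi(u))=0$.

If $K$ has a lift of size $s$, then an SDP of size $O(s^2+k)$ computes $\varphi$ near $0$. So part \ref{lifts-1} follows from Theorem \ref{thm:values}.

Under either assumption of part \ref{lifts-2}, $\varphi$ has presentations of size $\poly(s,k)$ on a dense open subset of a neighborhood of $0$. This follows from Lemma \ref{lem:sdp-to-pres} in the first case and from Proposition \ref{prop:circuit-to-pres} in the second. On a smaller dense open set the rank of the Hessian is locally constant. There we apply Lemma \ref{lem:flat}, and restrict $y$ to a short interval.

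Thus the points with the required property are dense in $\Gamma$. They form an open set, since the same polytope works for nearby points.
\end{proof}

\subsection{Valiant's classes and the permanent}

\begin{proof}[Proof of Corollary \ref{cor:vp}]
Clearly (2) implies (3). Applying Theorem \ref{thm:values} to $p=y-f_j(u)$ shows that (3) implies (1).

For the remaining implication we use the idea of \cite{TV}. Consider a circuit for $f$. By the identity $4ab=(a+b)^2-(a-b)^2$, we may assume that it uses only sums, constant multiples, and squares. We write each intermediate result as $g=g^+-g^-$ with $g^\pm\ge0$, by the rules
\[
u_i=\tfrac14(u_i+1)^2-\tfrac14(u_i-1)^2,\qquad
(g^+-g^-)^2=\bigl(2(g^+)^2+2(g^-)^2\bigr)-(g^++g^-)^2 .
\]
Sums and constants are split in the obvious way, and a negative multiple exchanges the two parts.

Thus $f^+$ and $f^-$ arise from the $(u_i\pm1)^2$ and nonnegative constants by sums, nonnegative multiples, and squares. Replace each assignment by the inequality that the result is at least the assigned expression. All these operations are increasing on nonnegative arguments. So the minimum of the last variable is $f^\pm(u)$. Each inequality is a psd constraint of order at most two, and $u$ appears only in the constant terms.

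These two programs are strictly feasible. By ordinary strong duality, $-f^-(u)$ is the value of a minimization SOCP whose objective is affine in $u$. Its direct sum with the program for $f^+$ computes $f$ everywhere, and has size $O(L(f)+k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:valiant}]
Assume (1). Then $\varphi(u)=\|u\|^2+\per u$ has a presentation of size $d^{O(1)}$ at $0$. Its Hessian there is $2I$, since $d\ge3$. Take a box $B$ from Lemma \ref{lem:curved}, small enough that $|\per u|\le\|u\|^2/2$ on $B$. For all small $\tau>0$,
\[
\{u:(u,\tau^2)\in E_B\}=\tau K_{d,\epsilon},\qquad\text{where }\epsilon=\tau^{d-2}.
\]
This proves (2). Clearly (2) implies (3).

Assume (3). The absolute value of the permanent is at most the product of the $\ell_1$ norms of the rows. By the Cauchy--Schwarz and the arithmetic--geometric mean inequalities, this product is at most $\|u\|^d$. So $\|u\|^2\le2$ on $K_{d,\epsilon}$, and its entire boundary lies in the zero set of
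\[
p=\|u\|^2+\epsilon\per u-1 .
\]
This polynomial is irreducible, since its top degree part is a multiple of the permanent, which is irreducible. The set $K_{d,\epsilon}$ is convex because it has a lift, and $0$ is in its interior. Theorem \ref{thm:lifts} gives $L(p)\le d^{O(1)}$, and the same bound follows for the permanent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:matching}]
Let $\mu$ be the matching polynomial of the complete bipartite graph with $d$ vertices on each side. As in \cite{Oliveira}, we use that $\mu$ is irreducible and encodes the permanent. We include short proofs of both facts.

Suppose $\mu=fg$ with nonconstant factors. Both are homogeneous and $\mu(x,0)=\prod_ix_i$, so each involves some $x_i$. Since $\mu$ has degree one in each $x_i$, every $x_i$ occurs in exactly one factor. The graph is connected, so some edge $ij$ has $x_i$ in $f$ and $x_j$ in $g$.

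Set all other edge variables to zero. Then the irreducible polynomial $x_ix_j-w_{ij}^2$ divides the nonzero product $fg$, so it divides one of the factors. That factor involves both $x_i$ and $x_j$, a contradiction. Thus $\mu$ is irreducible.

Now suppose the hyperbolicity cone has a lift of size $s$. By Theorem \ref{thm:lifts}, $L(\mu)\le\poly(s,d)$. We have $\mu(0,w)=\pm\per(w_{ij}^2)$. Substitute for $w_{ij}$ the degree $d$ Taylor polynomial of $\sqrt{1+u_{ij}}$, and discard all terms of degree larger than $d$. Truncation multiplies the circuit size by $O(d^2)$, and the result is $\pm\per(1+u_{ij})$. After a shift of the variables we get $L(\per)\le\poly(s,d)$. So polynomially bounded $s$ would imply $\VP=\VNP$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AHO} F.~Alizadeh, J.-P.~A. Haeberly, and M.~L. Overton. Primal-dual interior-point methods for semidefinite programming: convergence rates, stability and numerical results. \emph{SIAM J. Optim.} 8, 1998.

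\bibitem{Amini} N.~Amini. Spectrahedrality of hyperbolicity cones of multivariate matching polynomials. \emph{J. Algebraic Combin.} 50, 2019.

\bibitem{BM} S.~Basu and A.~Mohammad-Nezhad. On the complexity of analyticity in semi-definite optimization. arXiv:2301.06257.

\bibitem{BN} A.~Ben-Tal and A.~Nemirovski. \emph{Lectures on Modern Convex Optimization}. SIAM, 2001.

\bibitem{Berkowitz} S.~J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. \emph{Inform. Process. Lett.} 18, 1984.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{Bbook} P.~B\"urgisser. \emph{Completeness and Reduction in Algebraic Complexity Theory}. Springer, 2000.

\bibitem{Bfactors} P.~B\"urgisser. The complexity of factors of multivariate polynomials. \emph{Found. Comput. Math.} 4, 2004.

\bibitem{deKlerk} E.~de~Klerk. \emph{Aspects of Semidefinite Programming}. Kluwer, 2002.

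\bibitem{Fawzi} H.~Fawzi. On representing the positive semidefinite cone using the second-order cone. \emph{Math. Program.} 175, 2019.

\bibitem{FGPST} H.~Fawzi, J.~Gouveia, P.~A. Parrilo, J.~Saunderson, and R.~R. Thomas. Lifting for simplicity: concise descriptions of convex sets. \emph{SIAM Rev.} 64, 2022.

\bibitem{FS} H.~Fawzi and M.~Safey El Din. A lower bound on the positive semidefinite rank of convex bodies. \emph{SIAM J. Appl. Algebra Geom.} 2, 2018.

\bibitem{GPT} J.~Gouveia, P.~A. Parrilo, and R.~R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38, 2013.

\bibitem{HN} J.~W. Helton and J.~Nie. Semidefinite representation of convex sets. \emph{Math. Program.} 122, 2010.

\bibitem{Kaltofen} E.~Kaltofen. Factorization of polynomials given by straight-line programs. In \emph{Randomness and Computation}, JAI Press, 1989.

\bibitem{Kirwan} F.~Kirwan. \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}. Princeton University Press, 1984.

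\bibitem{KNZ} V.~Kolmogorov, S.~Naldi, and J.~Zapata. Certifying solutions of degenerate semidefinite programs. arXiv:2405.13625.

\bibitem{LRS} J.~R. Lee, P.~Raghavendra, and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. In \emph{STOC}, 2015.

\bibitem{LVZ} A.~Leykin, J.~Verschelde, and A.~Zhao. Newton's method with deflation for isolated singularities of polynomial systems. \emph{Theoret. Comput. Sci.} 359, 2006.

\bibitem{Meiburg} A.~Meiburg. $\exists\R\subseteq\mathsf{CH}$. arXiv:2610.10514.

\bibitem{Oliveira} R.~Oliveira. Conditional lower bounds on the spectrahedral representation of explicit hyperbolicity cones. In \emph{ISSAC}, 2020.

\bibitem{OpenAI} OpenAI. Hyperbolicity cones without semidefinite lifts. Preprint, github.com/openai/math, 2026.

\bibitem{Pataki} G.~Pataki. A combinatorial approach to Ramana's exact dual for semidefinite programming. arXiv preprint, October 2025.

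\bibitem{RRSW} P.~Raghavendra, N.~Ryder, N.~Srivastava, and B.~Weitz. Exponential lower bounds on spectrahedral representations of hyperbolicity cones. arXiv:1711.11497.

\bibitem{Ramana} M.~V. Ramana. An exact duality theory for semidefinite programming and its complexity implications. \emph{Math. Program.} 77, 1997.

\bibitem{S18} C.~Scheiderer. Spectrahedral shadows. \emph{SIAM J. Appl. Algebra Geom.} 2, 2018.

\bibitem{S21} C.~Scheiderer. Second-order cone representation for convex sets in the plane. \emph{SIAM J. Appl. Algebra Geom.} 5, 2021.

\bibitem{S25} C.~Scheiderer. Smooth hyperbolicity cones are second-order cone representable. Preprint, 2025.

\bibitem{SWW} S.~Sremac, H.~Woerdeman, and H.~Wolkowicz. Complete facial reduction in one step for spectrahedra. arXiv:1710.07410.

\bibitem{Strassen} V.~Strassen. Vermeidung von Divisionen. \emph{J. Reine Angew. Math.} 264, 1973.

\bibitem{Sturm} J.~F. Sturm. Error bounds for linear matrix inequalities. \emph{SIAM J. Optim.} 10, 2000.

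\bibitem{TV} S.~P. Tarasov and M.~N. Vyalyi. Semidefinite programming and arithmetic circuit evaluation. \emph{Discrete Appl. Math.} 156, 2008.

\bibitem{Valiant} L.~G. Valiant. Completeness classes in algebra. In \emph{STOC}, 1979.

\end{thebibliography}

\end{document}
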